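# Complete Bose–Einstein condensation in a trap throughout the dilute regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Seiringer proved complete condensation for the ground state of $N$ trapped bosons when $N\to\infty$ with $g=4\pi Na$ fixed. For asymptotically homogeneous traps we remove the restriction on $g$. The fraction of particles outside the Gross–Pitaevskii state is small whenever the gas parameter is small, uniformly in $N$ and $a$. This covers the whole Thomas–Fermi regime and the thermodynamic limit in a trap. The interaction may be any repulsive radial potential of finite range, including a hard core.

## 1. Introduction

Let $v_1:\mathbb R^3\to[0,\infty]$ be Borel and radial, vanish for $|x|>b_0$, and have scattering length $1$. Put $v=a^{-2}v_1(\cdot/a)$ and
$$H_N=\sum_{i=1}^N\big(-\Delta_i+V(x_i)\big)+\sum_{i<j}v(x_i-x_j).$$
The form domain consists of the $H^1$ functions of finite potential energy. Let $\gamma$ be the one-particle density matrix of a normalized bosonic ground state $\Psi$, with $\operatorname{Tr}\gamma=N$. Let $P^{\rm GP}$ project onto the positive normalized minimizer $\phi^{\rm GP}$ of
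$$\int|\nabla\phi|^2+V|\phi|^2+g|\phi|^4,\qquad g=4\pi Na .$$

### Previous results

*Traps.* Lieb and Seiringer [LS02] proved that $\gamma/N\to P^{\rm GP}$ for **fixed** $g$. In that limit the gas parameter $\bar\rho a^3$ is of order $N^{-2}$. For fixed $g$ and more regular potentials, the optimal rate is known [NNRT, BSS, NT], as are exponential bounds [BBR]. For $g\to\infty$ the energy and density are known [LSY, LSSY]. Condensation with diverging coupling was obtained in [DG] for soft interactions of range $N^{-\beta}$, $\beta<1/3$, which is not a dilute regime.

*The homogeneous gas.* Condensation in boxes whose size is tied to the gas parameter was proved in [ABS, F, J]. In 2026, OpenAI proved condensation in the thermodynamic limit [O1, O2], and then Bogoliubov's depletion formula [O3, O4]. These results concern the translation-invariant gas with hard spheres or bounded potentials.

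### New results

Assume that $V\ge0$ is continuous and that $V/V_\infty\to1$ at infinity, where $V_\infty$ is continuous, positive off the origin, and homogeneous of degree $s>0$. The cloud then has radius of order $(1+g)^{1/(s+3)}$, so its gas parameter is
$$Y=Na^3(1+g)^{-3/(s+3)} .$$

**Theorem 1.** *For every $\varepsilon>0$ there is $Y_0=Y_0(\varepsilon,V,v_1)>0$ such that, for all $N\ge1$ and $a>0$ with $Y\le Y_0$, every ground state satisfies*
$$\operatorname{Tr}\big|\gamma/N-P^{\rm GP}\big|\le\varepsilon .$$

For a harmonic trap this allows every $g\le c_\varepsilon N^{5/6}$. In particular it covers the usual thermodynamic limit in a trap, where the interaction is fixed, $N\to\infty$, and $N\times(\text{trap frequency})^3$ is a small constant. To my knowledge, not even a positive condensate fraction was known there. The theorem gives no explicit rate, so it does not improve the rates known at fixed $g$.

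The main case follows from a result for traps of arbitrary shape, stated in units of the healing length. Let $W\ge0$ be continuous, with $W\to\infty$ at infinity and $\min W<1$. Put $u=(1-W)_+$. Consider a sequence of data $(N,a,R,V)$, where each $V\ge0$ is locally bounded and tends to infinity, such that
$$a\to0,\qquad R\to\infty,\qquad \frac{8\pi aN}{R^3}\to\|u\|_1,\qquad V(R\,\cdot)\to W\ \text{locally uniformly}.\tag{H}$$
Assume also that $V(R\,\cdot)\ge1$ outside a fixed ball $\mathcal D$. **No relation between $a$ and $R$ is assumed.** Define $\varphi\ge0$ by $\varphi(x)^2=u(x/R)/(R^3\|u\|_1)$.

**Theorem 2.** *Let $\Psi\ge0$ be normalized bosonic ground states along this sequence. For every connected component $\Omega$ of $\{W<1\}$ there are unit vectors $\Phi\in L^2(\mathbb R^{3(N-1)})$ such that*
$$\big\|1_{R\Omega}(x_1)\,(\Psi-\varphi\otimes\Phi)\big\|_2\to0 .$$
*In particular, if $\{W<1\}$ is connected, then $\operatorname{Tr}\big|\gamma/N-|\varphi\rangle\langle\varphi|\big|\to0$.*

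### Method and credit

We show that the law of the other $N-1$ particles hardly depends on the position of the first. To do so we shift particles along a random chain and bound a second moment.

Shifting points along random paths goes back to Peres and Sly [PS], who used the paths of Benjamini, Pemantle and Peres [BPP]. Its use for the Bose gas is due to [O1–O3]. That includes the two-copy coupling of Brownian bridges, the detours around bad cells, and the normalized insertion used for low-count bounds. We prove the versions we need and import no theorem from those papers.

Two further inputs make the argument work in a trap.

1. The general bound $E_{N+1}-E_N\ge E_N/N$ supplies particles only in the inner part of the cloud. We obtain the sharp chemical potential by removing a particle at the edge (Lemma 1).
2. We bound correlation functions of all orders, without translation invariance or regularity of $v$ (Lemma 2).

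Besides the Feynman–Kac formula, we quote the following results.

**(a)** [LSSY, App. C] For $b>b_0a$ there is a radial $f\in H^1_{\rm loc}$ with $0\le f\le1$, $f=1$ for $|x|\ge b$, and $\int(2|\nabla f|^2+vf^2)=8\pi a/(1-a/b)$.

**(b)** (Dyson's lemma [LY]) If $U\ge0$ vanishes on $[0,b_0a]$ and $\int U(r)r^2dr\le1$, then $\int(|\nabla\psi|^2+\frac12v|\psi|^2)\ge a\int U(|x|)|\psi|^2$ on any ball centred at $0$.

**(c)** [LY; LSSY, Thm. 2.4] Let $e(n)$ be the Neumann ground-state energy of $n$ particles in a cube of side $\ell$ with $V=0$, and let $y=na^3/\ell^3$. Then $e(n)\ge4\pi an^2\ell^{-3}(1-Cy^{1/17})$ if $y$ is small and $\ell/a>Cy^{-6/17}$.

**(d)** [K, T] Call points of $\mathbb Z^3$ $*$-adjacent if their sup-distance is $1$. Let $A$ be finite and $*$-connected. Let $\partial A$ be the set of points outside $A$ that are $*$-adjacent to $A$ and joined to infinity by a nearest-neighbour path avoiding $A$. Then $\partial A$ is nearest-neighbour connected.

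**(e)** [LS06, Thms. 1, 2] For $V$ as in Theorem 1 and fixed $g$, the ground-state energy per particle converges to the Gross–Pitaevskii minimum. Any bosonic states with this limiting energy per particle satisfy $\gamma/N\to P^{\rm GP}$ in trace norm.

Sections 2–7 are in the setting of Theorem 2, and all estimates there hold sufficiently far along the sequence. Unless stated otherwise, $C$ and $c$ depend only on $W$, $\mathcal D$ and $v_1$. For measures, $\|\cdot\|$ is the total variation ($L^1$) norm.

## 2. Chemical potential and density

Let $E_M$ be the ground-state energy of $H_M$, with $E_0=0$, and put $\mu_M=E_M-E_{M-1}$. The infimum is the same without Bose symmetry: replace a function by the root mean square of its permutations.

Write $\mathbb E$ for expectation under $\Psi^2$. Testing the eigenvalue equation with $G^2\Psi$ gives
$$\langle G\Psi,(H_N-E_N)G\Psi\rangle=\mathbb E|\nabla G|^2\tag{1}$$
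for bounded real $G\in H^1_{\rm loc}$ with $\Psi\nabla G\in L^2$.

To insert a particle, take $f$ from (a) with $b=a^{2/3}$. For real $\chi\in C_c^\infty(\mathbb R^3)$ and $X=(x_1,\dots,x_M)$, set
$$F_\chi(y,X)=\chi(y)\min_jf(y-x_j),$$
where an empty minimum is $1$. Let $n_\chi(X)$ count the $x_j$ within distance $b$ of $\operatorname{supp}\chi$. Almost everywhere, the gradient of the minimum is the gradient of one of its terms. Hence for every $t>0$,
$$\int\Big(|\nabla_{y,X}F_\chi|^2+\sum_jv(y-x_j)F_\chi^2\Big)dy\le(1+t^{-1})\|\nabla\chi\|_2^2+(1+t)\frac{8\pi a}{1-a^{1/3}}\|\chi\|_\infty^2n_\chi,\tag{2}$$
$$\int F_\chi^2\,dy\ge\|\chi\|_2^2-Ca^2\|\chi\|_\infty^2n_\chi .\tag{3}$$

**Lemma 1.**

*(i) $\mu_M\le C$ for all $M\le N$.*

*(ii) Tile space by cubes $B$ of a fixed side $\ell$. Let $n_B$ be the number of particles in $B$, and $\bar n_B=N\int_B\varphi^2$. Then $\sum_B\mathbb E|n_B-\bar n_B|=o(N)$.*

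*(iii) For each fixed $C_1$, $\mu_M\ge1-o(1)$ uniformly for $N\le M\le N+C_1R^3$.*

*Proof.* (i) Fix a nonzero $\chi$ with $0\le\chi\le1$, and multiply an $M$-particle ground state by $F_{\chi(\cdot/R)}$. By (1)–(3) with $t=1/R$,
$$\mu_{M+1}\le\frac{\int W\chi^2+8\pi aM/R^3}{\int\chi^2}+o(1)$$
uniformly for $M\le N$. This proves (i).

(ii) Suppose $8\pi aM/R^3\to\int(\lambda-W)_+$ with $\min W<\lambda<1$. Letting $\chi\uparrow1_{\{W<\lambda\}}$ above gives $\limsup\mu_{M+1}\le\lambda$. Sum over $M$, using (i) and Fatou's lemma, to get
$$\limsup\frac{8\pi aE_N}{R^3}\le\int_{\min W}^1\lambda\,|\{W<\lambda\}|\,d\lambda=\|u\|_1-\tfrac12\|u\|_2^2 .\tag{4}$$

For a lower bound put $x=8\pi an/\ell^3$. By (c), $8\pi ae(n)/\ell^3\ge x^2/2-o(1)$ uniformly on compact subsets of $\{x>0\}$. Since $e\ge0$, this holds uniformly for $x\le9$. For $x>9$, use $e(n)\ge\lfloor n/p\rfloor e(p)$ with $p=\lceil\ell^3/\pi a\rceil$, which gives the lower bound $(2-o(1))x$. Thus, uniformly in $n$,
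$$8\pi ae(n)/\ell^3\ge h(x)-o(1),\qquad h(x)=\min(x^2/2,\,3x/2).$$
For $x,\lambda\ge0$ and $x_\lambda=(1-\lambda)_+$ we have
$$\tfrac12x^2+(\lambda-1)x+\tfrac12x_\lambda^2\ge\tfrac12(x-x_\lambda)^2 .\tag{5}$$
Treating $x\ge3$ separately, we obtain $h(x)+(\lambda-1)x+\frac12x_\lambda^2\ge\frac12\min(d,d^2)$, where $d=|x-x_\lambda|$.

Apply Neumann bracketing to $H_N-N$. Cubes that miss $R\mathcal D$ contribute nonnegatively. On each other cube take $\lambda=\inf_BV$ and $n=n_B$, and call the resulting deviation $d_B$. Then
$$\frac{8\pi a(E_N-N)}{R^3}\ge-\tfrac12\|u\|_2^2+\frac{\ell^3}{2R^3}\sum_B\mathbb E\min(d_B,d_B^2)-o(1).$$
By (4) and Cauchy–Schwarz, $R^{-3}\sum_B\mathbb E\,d_B\to0$. This gives (ii) for the cubes meeting $R\mathcal D$. Their $\bar n_B$ sum to $N$, so the remaining cubes contain $o(N)$ particles on average.

(iii) By (ii), the law of $x_1/R$ converges weakly to $u/\|u\|_1$. For $\delta>0$ choose a nonzero smooth $\chi$ compactly supported in $\{1-\delta<W<1\}$, and let $G=\chi(x_1/R)$. Since $H_N\ge E_{N-1}+V(x_1)$, identity (1) gives
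$$\mu_N\,\mathbb EG^2+\mathbb E|\nabla G|^2\ge(1-\delta-o(1))\,\mathbb EG^2 .$$
Here $\mathbb EG^2$ has a positive limit and $\mathbb E|\nabla G|^2=O(R^{-2})$. Hence $\liminf\mu_N\ge1$. Hypothesis (H) survives replacing $N$ by any $M\in[N,N+C_1R^3]$, which gives the uniformity. ∎

## 3. Estimates for many cells at once

Let $0<T\le1$. Let $\mathbb W$ be Wiener measure on paths $[-T,T]\to\mathbb R^3$, with generator $\Delta$ and Lebesgue-distributed starting point $\omega(-T)$. Put $w(\omega,\omega')=\exp(-\int v(\omega-\omega')dt)\in[0,1]$. By the Feynman–Kac formula,
$$\mathbb P(d\boldsymbol\omega)=e^{2TE_N}\Psi(\boldsymbol\omega(-T))\Psi(\boldsymbol\omega(T))\prod_{i<j}w(\omega_i,\omega_j)\prod_ie^{-\int V(\omega_i)dt}\,\mathbb W(d\omega_i)$$
is a probability measure whose marginal at each time is $\Psi^2$. For unbounded $v$ the formula follows by monotone convergence from $\min(v,n)$. We keep the symbol $\mathbb E$.

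**Lemma 2.** *For all $k\ge1$ and measurable $F\ge0$,*
$$\mathbb E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}F(\omega_{i_1},\dots,\omega_{i_k})\le(C/a)^k\int F\,d\mathbb W^{\otimes k},$$
*with $C$ independent of $k$ and $T$.*

*Proof.* First we show that, for finite $S\subset\mathbb R^3$ and $r>b_0a$,
$$-\Delta+\sum_{y\in S}v(\cdot-y)\ge car^{-3}\,1_{\{\operatorname{dist}(\cdot,S)<r\}} .\tag{6}$$
On the ball $|x-y|<3r$, (b) bounds the energy below by $car^{-3}$ times the mass in the shell $r<|x-y|<3r$. Poincaré's inequality and $a\le Cr$ replace the shell by the whole ball. Now let $y$ range over a maximal $2r$-separated subset of $S$. These balls have bounded overlap and cover $\{\operatorname{dist}(\cdot,S)<r\}$, so summing gives (6).

Let $k\le N$ and $y_1,\dots,y_k\in\mathbb R^3$. Put $G^2=\prod_{i\le k}e^{-|x_i-y_i|}$ and $t_i=\min_{j>k}|x_i-x_j|$, with $t_i=\infty$ if $k=N$. Then $|\nabla G|^2=kG^2/4$. Bound the energy of the last $N-k$ particles below by $E_{N-k}$, and apply (6) to each of the first $k$. By (1) and Lemma 1(i),
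$$car^{-3}\sum_{i\le k}\mathbb E[G^21_{\{t_i<r\}}]\le Ck\,\mathbb EG^2 .$$
Take $r$ to be a small constant times $a^{1/3}$. Then for some $i$, say $i=k$, we have $\mathbb EG^2\le2\mathbb E[G^21_{\{t_k\ge r\}}]$.

Symmetrize over the labels $k,\dots,N$. The sum of $e^{-|x-y_k|}$ over an $r$-separated set is at most $Cr^{-3}$, so
$$(N-k+1)\,\mathbb EG^2\le\frac Ca\,\mathbb E\prod_{i<k}e^{-|x_i-y_i|}.$$
By induction, $(N)_k\,\mathbb EG^2\le(C/a)^k$, where $(N)_k=N!/(N-k)!$.

Let $\psi_k(x)=\|\Psi(x,\cdot)\|_2$ for $x\in\mathbb R^{3k}$. Pointwise, $\Psi\le e^{E_N}(e^{\Delta}\otimes e^{-H_{N-k}})\Psi$. Hence $\psi_k\le e^{Ck}e^\Delta\psi_k$, and so $\psi_k^2\le e^{2Ck}e^\Delta\psi_k^2$. The kernel of $e^\Delta$ is at most $\prod_iCe^{-|x_i-y_i|}$. Therefore $(N)_k\|\psi_k\|_\infty^2\le(C/a)^k$.

Finally, drop from $\mathbb P$ all potential terms involving the first $k$ paths, and integrate out the other paths. This bounds the density of the first $k$ paths relative to $\mathbb W^{\otimes k}$ by $e^{2T(E_N-E_{N-k})}\|\psi_k\|_\infty^2$. ∎

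Fix $\delta>0$. For $L\ge2$ define the *cells* $Q_z=L(z+[0,1)^3)$, $z\in\mathbb Z^3$, and
$$\Lambda=\{z:Q_z\subset R\{W<1-\delta\}\},\qquad|\Lambda|\le CR^3/L^3 .$$

**Lemma 3.** *If $L=L(\delta)$ is large enough, then for every $A\subset\Lambda$ the $\Psi^2$-probability that each $Q_z$, $z\in A$, contains fewer than $1/a$ particles is at most $(Ca/\delta)^{|A|}$.*

*Proof.* Choose smooth $0\le\vartheta_z\le1$ supported inside $Q_z$, equal to $1$ on the concentric cube of side $L/2$, with $|\nabla\vartheta_z|\le C$. Choose normalized $\chi_z$ supported in the concentric cube of side $L/4$, with $\|\nabla\chi_z\|_2^2\le CL^{-2}$ and $\chi_z^2\le CL^{-3}$. Set
$$s_z=a\sum_j\vartheta_z(x_j)^2,\qquad G_A=\prod_{z\in A}\min\{1,(2-s_z)_+\}.$$
On $\{G_A>0\}$ we have $n_{\chi_z}\le2/a$ for $z\in A$, so $\int F_{\chi_z}^2dy\ge1-Ca$ by (3). There, let $\hat F_z$ be $F_{\chi_z}$ normalized in $L^2(dy)$ for each $X$. Use $\Psi G_A\prod_{z\in A}\hat F_z(y_z,X)$ as a trial function for $N+|A|$ particles.

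The new particles do not interact with one another. The cross terms in the $X$-gradient vanish because $\int\hat F_z\nabla_X\hat F_z\,dy=0$. Also $\nabla_X\hat F_z$ is an orthogonal projection, in $L^2(dy)$, of $\nabla_XF_{\chi_z}/\|F_{\chi_z}\|$. Thus (1) and (2) give
$$(E_{N+|A|}-E_N)\,\mathbb EG_A^2\le\mathbb E|\nabla G_A|^2+|A|\big(1-\delta+CL^{-2}+o(1)\big)\mathbb EG_A^2 .$$
Choose $L$ with $CL^{-2}\le\delta/4$, and apply Lemma 1(iii). The gradients $\nabla s_z$ are mutually orthogonal, and $|\nabla s_z|^2\le Cas_z$. Hence
$$\tfrac\delta2|A|\,\mathbb EG_A^2\le\mathbb E|\nabla G_A|^2\le Ca\sum_{z\in A}\mathbb EG_{A\setminus\{z\}}^2 .$$
Induction gives $\mathbb EG_A^2\le(Ca/\delta)^{|A|}$, and $G_A=1$ on the event in question. ∎

From now on $L=L(\delta)$.

## 4. A weakly interacting subsystem

### Clear particles

A path is *tame* if $|\omega(t)-\omega(t')|\le13L(|t-t'|/T)^{2/5}$ for all $t,t'$. Its diameter is then less than $18L$. It is *short* if it is tame and $|\omega(T)-\omega(-T)|\le1$. By scaling, a Brownian path is short with probability tending to $1$ as $T\to0$.

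Let $\omega$ be a short path starting in $Q_z$, and let $Q_z^*$ be the union of $Q_z$ and its 26 neighbours. Let $p^0_\omega$ be the Gaussian density at time $0$ of the Brownian bridge with the endpoints of $\omega$. Let $\mathsf B_{\omega,y}$ be the law of that bridge pinned to $y$ at time $0$. Define
$$\mathsf B_\omega=\int\tfrac12\big(p^0_\omega(y)+|Q_z^*|^{-1}1_{Q_z^*}(y)\big)\,\mathsf B_{\omega,y}\,dy .$$
A path with this law is a piecewise linear path plus two centred Brownian bridges. If $y\in Q_z^*$, the linear part has speed at most $6L/T$. Hence $\mathsf B_\omega(\text{tame})\to1$ as $T\to0$, uniformly in $\omega$. Put
$$k(\omega,\omega')=\int1_{\rm tame}(\zeta)\,(1-w(\zeta,\omega'))\,\mathsf B_\omega(d\zeta),$$
and put $k(\omega,\cdot)=0$ if $\omega$ is not short.

Particle $i$ is *clear* if $\omega_i$ is short and $\sum_{j\ne i}k(\omega_i,\omega_j)\le1/500$. Let $U_z$ count the particles that start in $Q_z$ and are not clear. Call $A\subset\Lambda$ *sparse* if it lies in one residue class modulo $100\mathbb Z^3$.

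**Lemma 4.** *Given $\eta'>0$, for every sufficiently small fixed $T$ we have $\mathbb E\prod_{z\in A}(aU_z)\le\eta'^{\,|A|}$ for all sparse $A$.*

*Proof.* Let $\mathfrak n(\omega)$ count the successive times at which $\omega$ has moved distance $1$ from its position at the previous such time, beginning at $-T$. For a Brownian motion $\mathsf b$ starting at $0$, the strong Markov property gives $\Pr(\mathfrak n\ge j)\le p_T^j$, where $p_T\to0$ as $T\to0$. Given $\lambda>0$, we may therefore assume $\mathrm E\,e^{2\lambda\mathfrak n(\mathsf b)}\le2$.

We claim that, with $C$ independent of $T$ and $\lambda$,
$$\int k(\omega,\omega')e^{\lambda\mathfrak n(\omega')}\,\mathbb W(d\omega')\le CTa .\tag{7}$$
Write $\omega'=x+\mathsf b$. The integral of $1-w(\zeta,x+\mathsf b)$ over $x$ is at most the volume of the $b_0a$-neighbourhood of the range of $\zeta-\mathsf b$. Divide time into $\lceil2T/a^2\rceil$ intervals of length at most $a^2$. On each, the oscillation of $\zeta-\mathsf b$ has $L^6$ norm at most $Ca+C_{L,T}a^2$. So for small $a$ the volume has $L^2$ norm at most $CTa$, and Cauchy–Schwarz gives (7).

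Fix paths $\omega_z$ starting in $Q_z$, $z\in A$, and let $\bar k=\sum_zk(\omega_z,\cdot)$. If $k(\omega_z,\omega')\ne0$, then $\omega'$ comes within $19L$ of $Q_z$. The path $\omega'$ is covered by $1+\mathfrak n(\omega')$ unit balls, each of which meets at most one of these regions. Hence
$$\bar k\le1+\mathfrak n,\qquad\sum_{z\ne z'}k(\omega_z,\omega_{z'})\le\mathfrak n(\omega_{z'}).$$
In particular, (7) gives $\int(e^{\lambda\bar k}-1)\,d\mathbb W\le C\lambda e^\lambda Ta|A|$.

The indicator that $i$ is not clear is at most
$$\big(1_{\rm not\ short}(\omega_i)+e^{-\lambda/500}\big)\exp\Big(\lambda\sum_{j\ne i}k(\omega_i,\omega_j)\Big).$$
Write $\prod_zU_z$ as a sum over choices of one particle in each cell, and insert this bound. The unchosen particles contribute $\prod_j\big(1+(e^{\lambda\bar k(\omega_j)}-1)\big)$. Expand this product and apply Lemma 2 to each term. The result is
$$\mathbb E\prod_{z\in A}(aU_z)\le\Big(CL^3\,\mathrm E\big[(1_{\rm not\ short}(\mathsf b)+e^{-\lambda/500})e^{\lambda\mathfrak n(\mathsf b)}\big]\,e^{C\lambda e^\lambda T}\Big)^{|A|}.$$
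Choose $\lambda$ large and then $T$ small. ∎

### Marked and usable particles

Fix integers $m\ge16$ and $D\ge1$. *Mark* each particle independently with probability $\theta=ma$. The marked particles satisfy Lemma 2 with $Cm$ in place of $C/a$.

Let $I$ be the set of marked particles with tame paths. Let $\mathcal F$ be generated by $I$, the endpoints of all paths, and the paths $\omega_j$ for $j\notin I$. For $i\in I$ put
$$h_i(\zeta)=1_{\rm tame}(\zeta)\,e^{-\int V(\zeta)dt}\prod_{j\notin I}w(\zeta,\omega_j).$$
Let $q_i$ be the bridge law with the endpoints of $\omega_i$, weighted by $h_i$ and normalized. Let $p_i$ be its density at time $0$.

Given all paths, a value of $I$ has probability $\prod_{i\in I}\theta1_{\rm tame}(\omega_i)\prod_{j\notin I}(1-\theta1_{\rm tame}(\omega_j))$. Therefore the law of $(\omega_i)_{i\in I}$ given $\mathcal F$ is
$$P\ \propto\ \prod_{i<j\in I}w(\omega_i,\omega_j)\prod_{i\in I}q_i(d\omega_i).\tag{8}$$
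Distinct $i,j\in I$ are *neighbours* if their starting points are within $40L$. Otherwise their factor $w$ equals $1$.

A particle $i\in I$ is *usable* if it starts in a cell of $\Lambda$ and:

- **(U1)** $\omega_i$ is short and $\int(1-h_i)\,d\mathsf B_{\omega_i}\le1/216$;
- **(U2)** it has at most $D$ neighbours;
- **(U3)** $|\omega_i(t)-\omega_j(t)|\ge a^{1/10}$ at both times $t=\pm T$, for every neighbour $j$.

Usability is $\mathcal F$-measurable. Within distance $18L$ of the cells of $\Lambda$ we have $V\le2$. So for a marked clear particle starting in such a cell, the integral in (U1) is at most $\mathsf B_{\omega_i}(\text{not tame})+4T+1/500$. We always take $T$ so small that such particles satisfy (U1).

**Lemma 5.** *There are $\sigma=\sigma(L,T)\in(0,1)$ and $\kappa=C_{L,T}\,a^{1/8}$ with the following properties.*

*(i) If usable $i,j$ start in adjacent cells, then $\int\min(p_i,p_j)\ge\sigma$.*

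*(ii) If $i$ is usable, $j$ is a neighbour of $i$, and $\omega'$ is any tame path with the endpoints of $\omega_j$, then $\int(1-w(\zeta,\omega'))\,q_i(d\zeta)\le\kappa$.*

*Proof.* (i) Let $i$ start in $Q_z$, and put $\bar h_i(y)=\int h_i\,d\mathsf B_{\omega_i,y}$. Then $p_i\ge p^0_{\omega_i}\bar h_i$. By (U1), both $1-\bar h_i$ and $1-\bar h_j$ have integral at most $L^3/4$ over $Q_z$. Thus $\int_{Q_z}\min(\bar h_i,\bar h_j)\ge L^3/2$. Both Gaussians are bounded below on $Q_z$ in terms of $L$ and $T$.

(ii) Here constants may depend on $L$ and $T$. By (U1), $q_i$ is at most twice the bridge law. Suppose $\zeta$ is tame and $w(\zeta,\omega')<1$. Then $|\zeta(t)-\omega'(t)|\le b_0a$ for some $t$. Tameness and (U3) force $T-|t|\ge ca^{1/4}$. At the nearest point of a time grid of spacing $a^{5/2}$, the two paths are within $Ca$ of each other. At such a time the bridge has density at most $Ca^{-3/8}$. A union bound over the grid gives $Ca^{-5/2}a^3a^{-3/8}=Ca^{1/8}$. ∎

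A cell $z\in\Lambda$ is *good* if at least $m/4$ usable particles start in it. Let $\mathcal B\subset\Lambda$ be the set of the other cells. It is $\mathcal F$-measurable.

**Lemma 6.** *Given $\eta\in(0,1)$, one can choose $T$, then any sufficiently large $m$, and then $D$, so that:*

*(i) $\mathbb P(A\subset\mathcal B)\le\eta^{|A|}$ for every finite $A\subset\mathbb Z^3$;*

*(ii) for $z\in\Lambda$, the expected number of marked unusable particles starting in $Q_z$ is at most $\eta m$;*

*(iii) a Brownian path is tame with probability at least $1-\eta$.*

*Proof.* If $z\in\mathcal B$, one of the five events in the table occurs. The right column gives a number $p$ such that the event occurs at every point of a sparse set $A$ with probability at most $p^{|A|}$.

| Event at $z$ | $p$ |
|---|---|
| Fewer than $1/a$ particles start in $Q_z$ | $Ca/\delta$ |
| $U_z\ge1/(2a)$ | $2\eta'$ |
| At least $1/(2a)$ clear particles start in $Q_z$, and fewer than $m/4$ of them are marked | $8/m$ |
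| More than $D$ marked particles start within $40L$ of $Q_z$ | $(CmL^3)^D/D!$ |
| Two such marked particles violate the inequality in (U3) | $Cm^2L^3a^{3/10}$ |

The first two bounds are Lemmas 3 and 4. The third is Chebyshev's inequality, with independence of the marks given the paths. The last two follow from Lemma 2, since the regions involved are disjoint for sparse $A$. We can make all five numbers at most $2\eta'$.

Any $A\subset\Lambda$ has a sparse subset $A'$ with $|A'|\ge10^{-6}|A|$. If $A\subset\mathcal B$, then one of the five events occurs on at least a fifth of $A'$. This has probability at most $5\cdot2^{|A'|}(2\eta')^{|A'|/5}$, which proves (i) for small $\eta'$.

By Lemma 2, the number $N_z$ of marked particles starting in $Q_z$ satisfies
$$\mathbb EN_z^2\le C(mL^3)^2 .\tag{9}$$
A marked clear particle starting in $Q_z$ is usable unless one of the last two events occurs. So the expectation in (ii) is at most $m\eta'+CmL^3\sqrt{\eta'}$. Finally, (iii) holds for small $T$. ∎

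## 5. Shifting particles along a chain

In this section we condition on $\mathcal F$ and work with the law $P$ in (8). Since $\kappa\to0$, we may assume $4D\kappa\le\sigma$.

A *chain* is a sequence $S=(i_0,\dots,i_k)$, $k\ge1$, of distinct usable particles in which consecutive particles start in adjacent cells. Let $w_S$ be the product of the factors $w$ over the neighbour pairs that meet $S$.

We construct two path configurations $\omega,\omega'$. Off $S$ they coincide and have the marginal law given by $P$. On $S$, start from $k+1$ independent *blocks*:

- Block $i_0$ is the pair $(\omega_{i_0},\omega'_{i_k})$, with law $q_{i_0}\otimes q_{i_k}$.
- For $1\le r\le k$, block $i_r$ is the pair $(\omega_{i_r},\omega'_{i_{r-1}})$. Draw $y$ with density proportional to $\min(p_{i_r},p_{i_{r-1}})$. Then draw the two paths independently from $q_{i_r}$ and $q_{i_{r-1}}$, each conditioned to be at $y$ at time $0$.

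Given the paths off $S$, reweight the blocks by $w_S(\omega)w_S(\omega')/\widetilde Z_S$, where $\widetilde Z_S$ is the normalizing constant. By construction, the unordered configurations satisfy
$$\{\omega_j(0)\}_{j\ne i_0}=\{\omega'_j(0)\}_{j\ne i_k}.\tag{10}$$
Reversing the chain exchanges $\omega$ and $\omega'$.

Before reweighting, the laws of $\omega_i$ and $\omega_i'$ are at most $q_i/\sigma$, by Lemma 5(i). Let $l_i\le1/\sigma$ be the density of the law of $\omega_i$ relative to $q_i$, so that $l_{i_0}=1$. Write $\mathrm E_0$ for expectation over the unweighted blocks, and $q_S=\bigotimes_{i\in S}q_i$. After reweighting, $\omega$ has law $L_SP$, where
$$L_S=\frac{Z_SF_S}{\widetilde Z_S},\qquad Z_S=\int w_S\,dq_S,\qquad F_S=\prod_{i\in S}l_i(\omega_i)\;\mathrm E_0[w_S(\omega')\mid\omega_S].$$

**Lemma 7.** *Let $S,S'$ be chains with the same first particle. Let $n$ be the number of pairs $(i,j)\in S\times S'$ that are equal or neighbours. Then*
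$$\int L_SL_{S'}\,dP\le\sigma^{1-|S\cap S'|}(1+2\kappa/\sigma)^{8Dn}.$$

*Proof.* We use the following observation. Integrate a product of some of the factors $w$ over the unweighted blocks of a chain, or over usable paths with laws $q_i$. Then *removing one factor increases the integral by a factor of at most $1+2\kappa/\sigma$.*

To see this, fix everything except one block (or path) that enters the factor. That block enters at most $2D$ factors, and no factor involves both of its paths. By Lemma 5(ii), each of these factors has $\mathrm E_0(1-w)\le\kappa/\sigma$. Their product therefore has mean at least $1/2$, and removing one raises the mean by at most $\kappa/\sigma$. The observation also shows that all the normalizing constants are positive.

Put $U=S\cup S'$, $O=S\cap S'$, $S''=S'\setminus O$ and $\lambda=(1+2\kappa/\sigma)^{2Dn}$. Condition on the paths off $U$. For $A\subset U$, let $w^A$ be the product of the factors inside $A$ and between $A$ and $I\setminus U$, and let $Z^A=\int w^A\,dq_A$. The conditional law is $w^Uq_U/Z^U$, and
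$$w^U\le w^Sw^{S''},\qquad Z_S\le Z^S,\qquad Z_{S'}\le Z^{S''},\qquad Z^SZ^{S''}\le\lambda Z^U .\tag{11}$$
The last inequality comes from removing the at most $n$ factors between $S$ and $S''$.

In $F_S$ and $\widetilde Z_S$, remove all factors involving $U\setminus S$. There are at most $2n$ of them. Call the results $F_1$ and $\widetilde Z_1$. Then $F_1$ depends only on $\omega_S$, and
$$\frac{F_S}{\widetilde Z_S}\le\lambda\frac{F_1}{\widetilde Z_1},\qquad\int F_1w^S\,dq_S=\widetilde Z_1 .$$

In $F_{S'}$ and $\widetilde Z_{S'}$, remove all factors involving $U\setminus S'$ or a block indexed by $O$. There are at most $2n+2D|O|\le4Dn$ of them. Also drop the $l_i$ with $i\in O$ from $F_{S'}$; their product is at most $\sigma^{1-|O|}$. Call the results $F_2$ and $\widetilde Z_2$. The remaining unprimed factors form exactly $w^{S''}$. By independence of the blocks, $F_2$ depends only on $\omega_{S''}$, and
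$$\frac{F_{S'}}{\widetilde Z_{S'}}\le\lambda^2\sigma^{1-|O|}\frac{F_2}{\widetilde Z_2},\qquad\int F_2w^{S''}\,dq_{S''}=\widetilde Z_2 .$$

Combining these bounds with (11) gives
$$L_SL_{S'}\frac{w^U}{Z^U}\le\lambda^4\sigma^{1-|O|}\,\frac{F_1w^S}{\widetilde Z_1}\cdot\frac{F_2w^{S''}}{\widetilde Z_2}.$$
The last two factors are probability densities in disjoint sets of variables. Integrate. ∎

## 6. Routes through good cells

For lattice paths $\Gamma,\Gamma'$, let $\mathcal I(\Gamma,\Gamma')$ count the pairs $(x,x')\in\Gamma\times\Gamma'$ with $|x-x'|_\infty\le41$. A *cluster* is a $*$-connected component of $\mathcal B$. The next lemma uses only Lemma 6(i), and its constants are absolute.

**Lemma 8.** *There are $\eta_0,\tau>0$ such that the following holds for $\eta\le\eta_0$ and $z\ne z'$. Outside an event of probability at most $C\eta$, determined by $\mathcal B$, there is a law on self-avoiding nearest-neighbour paths from $z$ to $z'$ in $\mathbb Z^3\setminus\mathcal B$ such that two independent samples satisfy*
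$$\mathrm E\,e^{\tau\mathcal I(\Gamma,\Gamma')}\le1/\eta .\tag{12}$$
*The distance of these paths from the segment $[z,z']$ is at most $C|z-z'|^{3/4}$ plus the size of the largest cluster.*

*Proof. Step 1: a reference walk.* By lattice symmetry assume $z=0$ and $z'=(n,z'')$ with $n=|z'|_\infty$. Let $\xi_{jk}$ be independent and uniform on $[-1,1]^2$, and put
$$\Xi(t)=\sum_{j,k}2^{3j/4}\,\xi_{jk}\,(1-|2^{-j}t-k|)_+ .$$
The sum is over integers $j\ge0$ and $k$ with $[(k-1)2^j,(k+1)2^j]\subset[0,n]$. Then $\Xi(0)=\Xi(n)=0$ and $|\Xi|\le Cn^{3/4}$. The Lipschitz constant of $\Xi$ is at most $C\sum_j2^{-j/4}$.

Round the points $(t,\,tz''/n+\Xi(t))$, $t=0,\dots,n$, to the lattice and join them by shortest lattice paths. Call this walk $\pi$. For an independent copy $\pi'$, the Lipschitz bound gives
$$\mathcal H:=\sum_{x\in\pi,\,x'\in\pi'}e^{-|x-x'|_\infty}\le C\sum_{t=0}^ne_t,\qquad e_t=e^{-c|\Xi(t)-\Xi'(t)|}.$$

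Let $0=t_0<t_1<\dots<t_p<n$, and put $d_r=\min(t_r-t_{r-1},\,n-t_r)$. If $d_p\ge2$, choose $j$ with $d_p/4<2^j\le d_p/2$, and let $k$ be an integer nearest to $2^{-j}t_p$. The variable $\xi_{jk}$ occurs in $\Xi(t_p)$ with coefficient at least $2^{3j/4}/2$. It does not occur in $\Xi(t_1),\dots,\Xi(t_{p-1})$. Integrating $e_{t_p}$ over this two-dimensional variable gives at most $Cd_p^{-3/2}$. The same bound is trivial for $d_p=1$. Iterating,
$$\mathrm E\prod_{r=1}^pe_{t_r}\le\prod_{r=1}^pCd_r^{-3/2}.$$
Since $\sum_dd^{-3/2}<\infty$, the sum of the right side over $t_1<\dots<t_p$ is at most $C^p$. Now use $e^{\lambda e_t}\le1+2\lambda e_t$ for $0\le\lambda\le1$ and expand the product over $t$. This gives
$$\mathrm E\,e^{\tau_1\mathcal H}\le C\quad\text{for some absolute }\tau_1>0 .\tag{13}$$

*Step 2: detours.* At most $C^k$ $*$-connected sets of size $k$ contain a given point. A cluster of size $k$ that contains $z$, or separates it from infinity, has a point within distance $k$ of $z$. So with probability at least $1-C\eta$, no cluster contains or encloses $z$ or $z'$. Assume this.

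If the walk meets a cluster $A$, then the vertices just before its first visit and just after its last visit lie in $\partial A$. By (d), we can replace the portion between them by a path in $\partial A$, and $\partial A$ is disjoint from $\mathcal B$. Repeat until the walk avoids $\mathcal B$, and then erase loops. This defines $\Gamma$. Each of its vertices lies on $\pi$ or is $*$-adjacent to a cluster meeting $\pi$. The distance bound follows.

*Step 3: encounters.* Call a set *linked* if it is connected under steps of sup-length at most $50$. Call it *relevant* if it is also within sup-distance $50$ of both $\pi$ and $\pi'$. Consider a pair counted by $\mathcal I(\Gamma,\Gamma')$ that is not in $\pi\times\pi'$. By Step 2, one of its points is $*$-adjacent to a linked component of $\mathcal B$ that is relevant. Hence
$$\mathcal I(\Gamma,\Gamma')\le C\mathcal H+C\Sigma,$$
where $\Sigma$ is the total size of the relevant linked components of $\mathcal B$.

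Fix $\pi,\pi'$, and sum over all possible families of disjoint relevant sets. Lemma 6(i) gives
$$\mathbb E\,e^{\Sigma}\le\exp\Big(\sum_{A\ \rm relevant}(e\eta)^{|A|}\Big)\le e^{C\eta\mathcal H}.$$
For the last step, note that a linked set of size $k$ within distance $50$ of both $x$ and $x'$ requires $|x-x'|_\infty\le100k$, and that there are at most $C^k$ such sets.

By (13), for small $\tau$ and $\eta_0$ the expectation of $e^{C\tau(\mathcal H+\Sigma)}$ over $\mathcal B,\pi,\pi'$ is at most $C$. Markov's inequality in $\mathcal B$ gives (12). ∎

Let $\nu_i$ be the law, given $\mathcal F$, of the unordered configuration $\{\omega_j(0)\}_{j\ne i}$ of all the other $N-1$ particles. Call a probability vector $\alpha$ on the usable particles starting in one cell *spread* if $\max_i\alpha_i\le m^{-1/2}$. Put $\nu_\alpha=\sum_i\alpha_i\nu_i$. The uniform vector of a good cell is spread, since $m\ge16$.

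**Lemma 9.** *Let $m$ be large enough in terms of $\eta$ and $\sigma$. Suppose that $z\ne z'$ are joined by a law on self-avoiding nearest-neighbour paths of good cells that satisfies (12). Then $\|\nu_\alpha-\nu_\beta\|\le\eta$ for all spread $\alpha$ at $z$ and $\beta$ at $z'$.*

*Proof.* Sample $\Gamma$. Independently choose one usable particle in each of its cells: by $\alpha$ at $z$, by $\beta$ at $z'$, and uniformly elsewhere. This gives a random chain $S$. Apply the construction of Section 5 to it.

The pair $(i_0,\omega)$ has density $\mathrm E[L_S(\omega)\mid i_0]$ relative to $\alpha\otimes P$. The second moment of this density is $\mathrm E\int L_SL_{S'}\,dP$, where $S$ and $S'$ share $i_0$ and are otherwise independent.

Given $\Gamma$ and $\Gamma'$, the two chains choose the same particle in a common cell other than $z$ with probability at most $m^{-1/2}$, independently over cells. Also $n\le\mathcal I(\Gamma,\Gamma')$ in Lemma 7. The second moment is therefore at most
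$$\mathrm E\,e^{\tau'\mathcal I}\le\eta^{-\tau'/\tau},\qquad\tau'=\frac{m^{-1/2}+16D\kappa}{\sigma},$$
by (12) and Jensen's inequality, once $\tau'\le\tau$. For large $m$, and then small $\kappa$, this is at most $1+\eta^2/4$. So the law of $(i_0,\omega)$ is within $\eta/2$ of $\alpha\otimes P$.

By reversal, the law of $(i_k,\omega')$ is within $\eta/2$ of $\beta\otimes P$. Now apply (10). ∎

## 7. Proof of Theorem 2

Fix $\varepsilon\in(0,1)$. Choose an open set $O$, with closure in $\Omega$, such that $\int_{\Omega\setminus O}u\le\varepsilon\|u\|_1$. Choose a connected finite union of closed balls $K\subset\Omega$ whose interior contains $\overline O$. There is $n_0\ge2$ such that any two points of $K$ are joined in $K$ by a polygonal line with at most $n_0$ segments.

Choose $\delta$ with $W<1-\delta$ on $K$. Put $L=L(\delta)$ and $\ell=\varepsilon$. The remaining parameters are chosen in the order $\eta,\,T,\,m,\,D$, as in Lemmas 6 and 9. The limit along the sequence is taken last.

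**Comparison with one cell.** Let $\Lambda_0\subset\Lambda$ consist of the cells that meet $RK$, and fix $z_*\in\Lambda_0$. If $z_*$ is good, let $\nu_*=\nu_\beta$ with $\beta$ uniform at $z_*$. Otherwise let $\nu_*$ be a fixed absolutely continuous probability measure.

Each $z\in\Lambda_0$ is joined to $z_*$ by between $1$ and $n_0$ nondegenerate segments that have lattice endpoints and lie within distance $3$ of $RK/L$. (If $z=z_*$, go to an adjacent cell and back.) The probability that some cluster has more than $\sqrt R$ points is at most $CR^3(C\eta)^{\sqrt R}$, which tends to $0$. If there is no such cluster, the routes of Lemma 8 stay within $O(R^{3/4})$ of $RK/L$, and hence in $\Lambda$.

Lemmas 8 and 9 thus give an event $\mathcal G_z\in\mathcal F$, with $\mathbb P(\mathcal G_z^c)\le Cn_0\eta$, on which
$$\|\nu_\alpha-\nu_*\|\le n_0\eta\quad\text{for every spread }\alpha\text{ at }z .\tag{14}$$

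**Factorization of the position law.** Let $\mathcal C$ be the set of cubes of side $\ell$ that meet $RO$. Write $x_i=\omega_i(0)$. For $B\in\mathcal C$ define the measure
$$M_B=\mathbb E\sum_i1_B(x_i)\,\delta_{\{x_j\}_{j\ne i}} .$$
Viewed as a symmetric measure on $\mathbb R^{3(N-1)}$, it has density $N\int_B\Psi(x,\cdot)^2dx$. Below, sums over $B$ run over $\mathcal C$, and we use $mR^3\le C\theta N$ repeatedly.

We may restrict the sum defining $M_B$ to marked particles and divide by $\theta$. A marked particle with $x_i\in\bigcup\mathcal C$ either is not tame or starts in a cell of $\Lambda_0$. By Lemmas 2 and 6, the expected number of such particles that are unusable is at most $C\eta mR^3$.

For usable $i$, the law of $\omega_i$ given $\mathcal F$ and all other paths is within $2D\kappa$ of $q_i$, by Lemma 5(ii). Writing $p_i(B)=\int_Bp_i$, we get
$$\sum_B\Big\|M_B-\theta^{-1}\mathbb E\sum_{i\ \rm usable}p_i(B)\,\nu_i\Big\|\le(C\eta+2D\kappa)N .\tag{15}$$

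Next we replace $\nu_i$ by $\nu_*$. Let $t_{z,B}$ be the sum of $p_i(B)$ over the usable $i$ starting in $Q_z$. It vanishes unless $z\in\Lambda_0$. For each $z$ it is nonzero for at most $C(L/\ell)^3$ cubes, and $\sum_Bt_{z,B}\le N_z$.

If $t_{z,B}\ge\sqrt m$, then the vector $p_i(B)/t_{z,B}$ is spread, and (14) applies on $\mathcal G_z$. In all other cases use $\|\nu_i-\nu_*\|\le2$. By (9), the total error of the replacement is at most
$$\frac1\theta\sum_{z\in\Lambda_0}\Big(C\sqrt m\,\frac{L^3}{\ell^3}+n_0\eta\,\mathbb EN_z+2\mathbb E[N_z1_{\mathcal G_z^c}]\Big)\le CN\Big(\frac1{\sqrt m\,\ell^3}+\sqrt{n_0\eta}\Big),\tag{16}$$
provided $n_0\eta\le1$.

It remains to replace $t_B=\theta^{-1}\sum_zt_{z,B}$ by $\bar n_B$. Let $n_B'$ count the marked particles in $B$ at time $0$. The argument for (15) also gives
$$\sum_B\mathbb E\big|t_B-\theta^{-1}\mathbb E[n'_B\mid\mathcal F]\big|\le(C\eta+2D\kappa)N.$$
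Moreover $\mathbb E|\theta^{-1}n_B'-n_B|\le(\mathbb En_B/\theta)^{1/2}$. Jensen's inequality, Cauchy–Schwarz and Lemma 1(ii) now yield
$$\sum_B\mathbb E|t_B-\bar n_B|\le\big(C\eta+C(m\ell^3)^{-1/2}+o(1)\big)N .\tag{17}$$

Choose $\eta$ small and then $m$ large. By (15)–(17),
$$\sum_{B\in\mathcal C}\big\|M_B-\bar n_B\,\mathbb E\nu_*\big\|\le\varepsilon N .\tag{18}$$

**From the position law to the wave function.** The probability measure $\mathbb E\nu_*$ is absolutely continuous. Let $\Phi\ge0$ be the square root of its symmetric density.

For $F\ge0$, let $F^\flat$ equal, on each cube of side $\ell$, the root mean square of $F$ over that cube in the first variable. Since $(\sqrt x-\sqrt y)^2\le|x-y|$, (18) gives
$$\big\|1_{RO}(x_1)(\Psi^\flat-\varphi^\flat\otimes\Phi)\big\|_2^2\le\varepsilon .$$
On a cube where $F$ has mean $\bar F$,
$$\|F^\flat-\bar F\|_2=\|F\|_2-\|\bar F\|_2\le\|F-\bar F\|_2 .$$
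Poincaré's inequality and Lemma 1(i) therefore give $\|\Psi-\Psi^\flat\|_2\le C\ell\sqrt{E_N/N}\le C\varepsilon$. Also $\|\varphi-\varphi^\flat\|_2\to0$, by uniform continuity of $\sqrt u$.

Finally, $u$ vanishes on $\partial\Omega$. By the weak convergence of the law of $x_1/R$, both $\Psi^2$ and $\varphi^2$ give mass at most $\varepsilon+o(1)$ to $\{x_1\in R(\overline\Omega\setminus O)\}$. Hence
$$\limsup\ \inf_{\|\Phi\|_2=1}\big\|1_{R\Omega}(x_1)(\Psi-\varphi\otimes\Phi)\big\|_2\le C\sqrt\varepsilon .$$
Since $\varepsilon$ is arbitrary, the first claim follows.

If $\Omega=\{W<1\}$, then $\varphi\otimes\Phi$ is a unit vector supported in $\{x_1\in R\Omega\}$. So $\|\Psi-\varphi\otimes\Phi\|_2\to0$, and the trace-norm statement follows. ∎

## 8. Proof of Theorem 1

Put $d(\Psi)=\|((1-P^{\rm GP})\otimes1)\Psi\|_2$. Then $\operatorname{Tr}|\gamma/N-P^{\rm GP}|\le2d(\Psi)$.

As observed in [O3], it suffices to treat $\Psi\ge0$. Indeed, the positive and negative parts of $\operatorname{Re}\Psi$ and $\operatorname{Im}\Psi$ are ground states or zero, and $d$ is a seminorm.

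So we must show that $d(\Psi)\to0$ along every sequence with $Y\to0$ and $\Psi\ge0$. Passing to a subsequence, assume $g\to g_\infty\in[0,\infty]$.

**Case $g_\infty=\infty$.** Take $W=V_\infty$. The set $\{W<1\}$ is star-shaped, hence connected. Define $r$ by $r^{s+3}\|u\|_1=2g$, and measure lengths in units of $r^{-s/2}$. The new data are
$$a'=ar^{s/2},\qquad R=r^{1+s/2},\qquad V'(Rx)=r^{-s}V(rx).$$
Then $R\to\infty$, $8\pi a'N/R^3=\|u\|_1$, and $a'^2=8\pi Na^3/(\|u\|_1r^3)\le CY\to0$. Also $V'(R\,\cdot)\to W$ locally uniformly, and $V'(R\,\cdot)\ge1$ outside a fixed ball. Theorem 2 applies. It remains to show that $\|\phi^{\rm GP}-\varphi\|_2\to0$ in the new units.

Let $\tilde u(x)=\|u\|_1R^3\phi^{\rm GP}(Rx)^2$ and $u'=(1-V'(R\,\cdot))_+$. Let $E^{\rm GP}$ be the Gross–Pitaevskii minimum. Drop the kinetic energy and apply (5) to get
$$\|u\|_1(E^{\rm GP}-1)\ge\tfrac12\|\tilde u-u'\|_2^2-\tfrac12\|u'\|_2^2 .$$
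Smooth approximations of $\sqrt u$, dilated by $R$ and normalized, have kinetic energy $O(R^{-2})$. They show that the left side has limsup at most $-\frac12\|u\|_2^2$. Since $u'\to u$ in $L^2$, also $\tilde u\to u$ in $L^2$. The masses agree and $u$ has compact support, so the convergence holds in $L^1$. Taking square roots gives $\|\phi^{\rm GP}-\varphi\|_2\to0$.

In the remaining cases we use that $\phi^{\rm GP}\in L^2$ depends continuously on $g\in[0,\infty)$. This follows from compactness and uniqueness of the minimizer.

**Case $0<g_\infty<\infty$.** Here $Y\to0$ forces $N\to\infty$. Dilation by $\lambda=g_\infty/g\to1$ changes the scattering length to $g_\infty/(4\pi N)$, and multiplies the kinetic and interaction energies by $\lambda^{-2}$. By our assumptions on $V$,
$$V(\lambda^{\pm1}x)\le(1+o(1))V(x)+o(1)$$
uniformly in $x$. Comparing energies in both directions shows that the dilated $\Psi$ has the limiting ground-state energy per particle for the fixed coupling $g_\infty$. Now (e) gives $d(\Psi)\to0$.

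**Case $g_\infty=0$.** Apply (1)–(3) with a fixed $\chi$ and a fixed large $t$. Since $Na\to0$, this gives $E_N/N\le e_0+o(1)$, where $e_0$ is the lowest eigenvalue of $-\Delta+V$. This eigenvalue is simple and isolated, and $v\ge0$. So $\gamma/N$ converges to its eigenprojection, which is $P^{\rm GP}$ at $g=0$. ∎
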